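\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\p{\partial}
\def\proof{\medbreak\noindent{\bf Proof.} }
\def\proofof#1{\medbreak\noindent{\bf Proof of #1.} }
\def\QED{\qed\medskip}

\title{Crossing probabilities determine the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical site percolation on the triangular grid in a compact
Riemann surface with boundary, such as a planar domain with holes.
We prove that the crossing probabilities between subarcs of one arbitrarily
short boundary arc determine the surface, up to conformal equivalence and
reflection. The proof rests on a formula valid in every topology: two boundary
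arcs are joined by $k$ distinct clusters with probability
$\exp\bigl(-(2\pi/3+o(1))Rk^2\bigr)$, where $R$ is the electrical resistance
between them. In planar domains we also find how many of these clusters pass
to the left of a given point.
\end{abstract}

Langlands, Pouliot and Saint-Aubin~\cite{LPS} proposed that the crossing
probabilities of critical percolation on a Riemann surface depend only on its
conformal structure. In the disk, the formulas of Cardy~\cite{Cardy92}, Watts
and Schramm~\cite{Schramm} express such probabilities through conformal
invariants; for the proofs of the first two see~\cite{Smirnov,Dubedat}.
Exact formulas are also known for the mean number of crossing
clusters~\cite{HS} and for some events in an annulus~\cite{SXZ}.
Schramm suggested that percolation probabilities should quite generally be
governed by boundary value problems. Here we show that, on any surface with
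boundary, the probability of many crossing clusters is governed by the mixed
problem for Laplace's equation. This yields a converse to conformal
invariance: percolation retains \emph{all} of the conformal structure, and
reveals it on any piece of the boundary. Some remarks on the scope of the
results are collected at the end.

\medskip

Let $\Sigma$ be a compact connected Riemann surface with nonempty boundary.
We regard it as a region with analytic boundary in a slightly larger open
surface $\Sigma'$. By~\cite{GN} there is a locally injective holomorphic map
$\Sigma'\to\C$. Fix one, and use it to pull back the Euclidean metric and the
triangular grid of mesh $\delta$. (For a planar domain, take the identity.)
Color the sites black or white by independent fair coins.

A {\bf cluster} is a connected component of the set of black sites in
$\Sigma$. A site of $\Sigma$ is {\bf on} a closed arc $I\subset\p\Sigma$ if
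some edge joining it to a site outside $\Sigma$ meets $I$. For disjoint closed
arcs $I,J\subset\p\Sigma$, let $N=N(I,J)$ be the number of clusters having a
site on $I$ and a site on $J$. We call these clusters {\bf spanning}, and
write $I\leftrightarrow J$ if there is one.

\begin{theorem}\label{inverse}
Let $\Sigma_1,\Sigma_2$ be two such surfaces, and let
$\phi:\Gamma_1\to\Gamma_2$ be a homeomorphism between open arcs
$\Gamma_i\subset\p\Sigma_i$. Suppose that
$$
\lim_{\delta\downarrow0}\Bigl(
\P\bigl[I_l\leftrightarrow J_l\hbox{ for all }l\bigr]-
\P\bigl[\phi(I_l)\leftrightarrow\phi(J_l)\hbox{ for all }l\bigr]\Bigr)=0
$$
for every finite list of pairs $(I_l,J_l)$ of closed subarcs of $\Gamma_1$
with $I_l\cap J_l=\emptyset$. Then $\phi$ extends to a conformal or
anticonformal homeomorphism from $\Sigma_1$ onto $\Sigma_2$.
\end{theorem}

Nothing is assumed about the topology of the two surfaces. Thus the genus, the
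number of holes and all the moduli can be read off from $\Gamma_1$.

\medskip

Theorem~\ref{inverse} will be deduced from the following formula. Let $u$ be
the bounded harmonic function in $\Sigma$ which equals $0$ on $I$ and $1$ on
$J$, and has zero normal derivative on the rest of $\p\Sigma$. The resistance,
or extremal distance, between the two arcs is
$$
R=R(I,J):=\Bigl(\int_\Sigma|\nabla u|^2\Bigr)^{-1}.
$$

\begin{theorem}\label{ohm}
If $k\to\infty$ and $k\delta\to0$, then
$$
\log\P\bigl[N(I,J)\ge k\bigr]=-\Bigl(\frac{2\pi}3+o(1)\Bigr)\,R(I,J)\,k^2 .
$$
\end{theorem}

Some restriction on $k$ is needed, since $N=O(1/\delta)$. The proof applies
equally to two opposite sides of a rectangle, where $u$ is linear. For
rectangles, Aizenman~\cite{Aizenman} proved that the logarithm has order
$k^2$. He conjectured that there is a single asymptotic constant, the same for
the square as for a long strip. Cardy~\cite{Cardy98} predicted the exponents
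for long strips, and explained the value $2\pi/3$ by the energy of a linear
height function in the Coulomb gas. His exponents, which concern fixed $k$ and
$R\to\infty$, were proved in~\cite{LSW,SW}. Theorem~\ref{ohm} confirms
Aizenman's conjecture for this model, with Cardy's constant.

The method also shows where the clusters go. Suppose that $\Sigma\subset\C$
and that $I$ and $J$ lie on its outer boundary. The rest of the outer boundary
consists of a left arc and a right arc, as seen when traveling from $I$ to
$J$. Let $\theta$ be the harmonic conjugate of $u$, normalized by an affine
change to be $0$ on the left arc and $1$ on the right arc. It is single
valued, because no current enters the holes. For an interior point $z$, let
$L(z)$ be the number of spanning clusters containing a path from $I$ to $J$
that passes to the left of $z$.

\begin{theorem}\label{left}
If $k\to\infty$ and $k\delta\to0$, then conditionally on $N(I,J)\ge k$, the
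ratio $L(z)/k$ tends to $\theta(z)$ in probability.
\end{theorem}

When $\Sigma$ is simply connected and the arcs shrink to points, $\theta$
becomes Schramm's left-passage probability~\cite{Schramm} for $\kappa=4$,
although a single percolation interface obeys his formula with $\kappa=6$.

\medskip

We now recall what is needed about percolation. Below, $c$ and $C$ are
positive constants which may change from line to line, and $B(x,r)$ is a disk.
We use freely the Harris and BK inequalities and the RSW estimates;
see~\cite{Grimmett}.

A {\bf lattice quad} $Q$ is a simply connected union of hexagons of the dual
grid, whose boundary is divided into left, top, right and bottom sides. A quad
with piecewise smooth sides is identified with a lattice quad approximating it
to within $O(\delta)$. A {\bf crossing} is a path from the left side to the
right side. Let $M(Q)$ be the largest number of disjoint black crossings.

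\smallskip
(a) By Menger's theorem and the self-matching property of the grid, $M(Q)$ is
the least number of black sites on a path from the bottom to the top.

\smallskip
(b) By color switching~\cite{ADA,SW}, $\P[M(Q)\ge j]$ is also the probability
that there are $j$ disjoint crossings whose colors, from bottom to top, form
any prescribed sequence.

\smallskip
(c) If $Q$ is a planar quad with piecewise smooth sides, and $\rho$ is the
extremal distance between its left and right sides, then $\P[M(Q)\ge j]$ tends
as $\delta\downarrow0$ to a number $q_j(\rho)>0$ depending only on $j$ and
$\rho$. For fixed $j$,
\begin{equation}\label{long}
\log q_j(\rho)=-\frac\pi6\,j(j+1)\,\rho+O_j(1),\qquad\rho\to\infty .
\end{equation}
These facts come from the convergence of the exploration path to
$\mathrm{SLE}_6$~\cite{Smirnov,CN} and the exponents of~\cite{LSW}; see
\cite[\S3]{SW}.

\smallskip
By monotonicity in $Q$ and compactness, (c) holds uniformly in the following
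sense. If $\rho'<\rho<\rho''$, then for all Euclidean rectangles of aspect
ratio $\rho$, in any position,
\begin{equation}\label{unif}
q_j(\rho'')-o(1)\le\P[M\ge j]\le q_j(\rho')+o(1)
\end{equation}
as the size of the rectangle divided by $\delta$ tends to infinity.

Let $Y(x,r)$ be the largest number of disjoint black paths from $B(x,r)$ to
the complement of $B(x,2r)$. Let $\mathcal G(x,r,m)$ be the event that the
open annulus between these two disks contains $m$ disjoint black circuits
around $x$. On $\Sigma'$ we only use disks small enough to be Euclidean. The
first lemma is essentially due to Aizenman~\cite{Aizenman}.

\begin{lemma}\label{rough}
If $r\ge\delta$, then $\P[Y(x,r)\ge m]\le Ce^{-cm^2}$.
If $r\ge Cm\delta$, then $\P[\mathcal G(x,r,m)]\ge e^{-Cm^2}$.
\end{lemma}

\proof
For the second claim, split the annulus into $m$ thin annuli. By RSW and
Harris, each contains a black circuit with probability at least $e^{-Cm}$.

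By RSW and BK, the variables $Y(x,s)$ with $s\ge\delta$ have a uniformly
bounded exponential moment. For the first claim we may assume that $m$ is
large and $m\le Cr/\delta$. Put $n=\lfloor\eps m\rfloor$ and $s=r/(10n)$,
where $\eps$ is a small constant; then $s\ge\delta$. Cover the annulus by
$O(n^2)$ disks $B(x_i,s)$ with bounded overlap. A path across the annulus
meets at least $n$ of them, so $\sum_iY(x_i,s)\ge n\,Y(x,r)$. The summands
fall into a bounded number of independent families. The inequalities of
H\"older and Markov therefore give $\P[Y(x,r)\ge m]\le\exp(-cnm+Cn^2)$, which
suffices when $\eps$ is small.
\QED

Using independent concentric annuli, we find that for $r\ge C\delta$ the
probability of $m$ disjoint black paths from $B(x,r)$ to the complement of
$B(x,r')$ is at most
\begin{equation}\label{narrow}
\bigl(Ce^{-cm^2}\bigr)^{\lfloor\log_4(r'/r)\rfloor}.
\end{equation}

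The error term in~\eqref{long} could a priori be of order $j^2$, and we shall
need short rectangles. The main step is to show that many crossings are no
cheaper, per unit length, in a short rectangle than in a long one.

\begin{lemma}\label{short}
For every $\rho>0$,
$\displaystyle\limsup_{j\to\infty}j^{-2}\log q_j(\rho)\le-\pi\rho/6$.
\end{lemma}

\proof
We build a long rectangle from short ones, losing only a small fraction of the
crossings. Work in the plane, and let $\delta\downarrow0$ along a sequence for
which the vertical lines $\{x=i\rho\}$, $i\in\Z$, are lines of the grid. The
grid is symmetric in each of them. Let $Q=[0,\rho]\times[0,1]$. We may assume
that a crossing of $Q$ visits each vertical side only once.

Fix a small $\eps>0$ and a large integer $K$. Divide each vertical side into
$b$ intervals of length $s=1/b<\rho/3$. A family of $j$ disjoint crossings has
a {\bf profile} $(m_1,\dots,m_b)$ on each of these sides, where $m_a$ is the
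number of endpoints in the $a$-th interval. By~\eqref{narrow}, we can fix $b$
so that for all large $j$, and then small $\delta$, the probability that some
family has an entry $m_a>\eps j$ is at most $e^{-\pi\rho j^2}$. Hence there is
a pair of profiles with all entries at most $\eps j$ such that the increasing
event $\mathcal A$ of having $j$ disjoint black crossings with these profiles
satisfies
\begin{equation}\label{pigeon}
\P[M(Q)\ge j]\le e^{-\pi\rho j^2}+(j+1)^{2b}\,\P[\mathcal A].
\end{equation}

Divide $Q_n=[0,n\rho]\times[0,1]$ into $n$ blocks congruent to $Q$. In these
blocks require alternately $\mathcal A$ and its mirror image. Two adjacent
blocks then have the same profile on the line between them, which we call a
{\bf seam}. For the $a$-th interval of a seam, with center $x$, put
$$
m^*(x):=\sum_{|a'-a|\le2}m_{a'}\le5\eps j,
$$
and require also the event $\mathcal G(x,s,Km^*(x))$. On each seam,
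$\sum_xm^*(x)^2\le25\sum_am_a^2\le25\eps j^2$. All these events are
increasing. By Harris and Lemma~\ref{rough}, for small $\delta$ they occur
together with probability at least
\begin{equation}\label{together}
\bigl(\P[\mathcal A]\,e^{-CK^2\eps j^2}\bigr)^n .
\end{equation}
We claim that they imply
\begin{equation}\label{jprime}
M(Q_n)\ge j':=\Bigl\lfloor\frac{(1-5\eps)\,j}{1+1/K}\Bigr\rfloor .
\end{equation}

By (a), it suffices to show that the number $T$ of black sites on a simple
path $\eta$ from the bottom to the top of $Q_n$ is at least $j'$. If $\eta$
avoids the seams, it meets all $j$ crossings of some block. Otherwise, let
$z_1$ be its first site on a seam. Given $z_t$, let $x_t$ be the center of the
interval containing $z_t$, and follow $\eta$ from $z_t$ until it leaves
$B(x_t,2s)$ or ends. Let $w_t$ be the last site of this stretch that lies in
that disk and on the seam. If $\eta$ does leave the disk, let $z_{t+1}$ be its
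first site on any seam from the time of exit on, if there is one. Let $\tau$
be the last index for which $z_\tau$ is defined.

For $t<\tau$, the path crosses the annulus of $\mathcal G(x_t,s,Km^*(x_t))$
between $z_t$ and $z_{t+1}$. Therefore
\begin{equation}\label{toll}
T\ge K\sum_{t<\tau}m^*(x_t).
\end{equation}

For a site $z$ on a vertical side of a block, let $U(z)$ be the number of the
$j$ crossings of that block whose endpoint on this side is not above $z$. By
planarity, a path in the block from $z$ to $z'$ has at least $U(z')-U(z)$
black sites other than $z$. Likewise, a path from the bottom to $z'$ has at
least $U(z')$ black sites, and a path from $z$ to the top has at least
$j-U(z)$ other than $z$. Now each of the parts of $\eta$ from its start to
$z_1$, from $w_t$ to $z_{t+1}$, and from $w_\tau$ to its end lies in a single
block. Adding their contributions gives
$$
T\ge j-\sum_{t\le\tau}\bigl(U(w_t)-U(z_t)\bigr).
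$$
Here $U(w_t)$ and $U(z_t)$ may refer to different blocks. But the profiles
agree on the seam, and $w_t$ is at most two intervals away from $z_t$. So the
$t$-th term is at most $m^*(x_t)$. With~\eqref{toll} we obtain
$T\ge j-T/K-5\eps j$, which proves~\eqref{jprime}.

Compare~\eqref{together} with $\P[M(Q_n)\ge j']$, take $n$-th roots, and let
$\delta\downarrow0$ and then $n\to\infty$. By (c),
$$
\limsup_{\delta\downarrow0}\P[\mathcal A]\le
\exp\Bigl(CK^2\eps j^2-\frac\pi6\,\rho\,j'(j'+1)\Bigr).
$$
Insert this in~\eqref{pigeon}, and let $j\to\infty$, $\eps\to0$ and
$K\to\infty$, in that order.
\QED

The next lemma turns this local estimate into a Dirichlet energy. Let
$\Sigma_0$ be $\Sigma$, or $\Sigma$ with a small open disk removed. Let $f$ be
a continuous map from $\Sigma_0$ to $\R$ or to a circle $\R/a\Z$, with energy
$$
D:=\int_{\Sigma_0}|\nabla f|^2\in(0,\infty).
$$
Call a value $t$ {\bf regular} if $f$ extends smoothly to a neighborhood of
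$f^{-1}(t)$ in $\Sigma'$, and neither $f$ nor its restriction to $\p\Sigma_0$
has a critical point on $f^{-1}(t)$. Fix a compact set $F$ of regular values.
A {\bf strip} of width $h$ is a set $S=f^{-1}\bigl((t,t+h)\bigr)$ with
$[t,t+h]\subset F$. Let $X(S)$ be the number of connected components of the
black sites of $S$ which come within $\delta$ of both level curves $\{f=t\}$
and $\{f=t+h\}$.

\begin{lemma}\label{strips}
For every $\eps>0$ there is an $H>0$ with the following property. If $W$ is
large enough and $W\delta$ is small enough, then every family of disjoint
strips of width $h=H/W$ satisfies
$$
\P\Bigl[h\sum_SX(S)\ge W\Bigr]\le
\exp\Bigl(-\Bigl(\frac{2\pi}3-\eps\Bigr)\frac{W^2}{D}\Bigr).
$$
\end{lemma}

\proof
It suffices to prove this with $C\eps$ in place of $\eps$. Fix
$\ell=\eps^{-2}$. A {\bf cell} is a Euclidean rectangle with sides
$(1-\eps)w$ and $\ell w$, for some $w$. Let $Z$ be the number of components of
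its black sites that join its two long sides. Any two of these are separated
by a white crossing, so $\P[Z\ge x]\le\P[M\ge2x-1]$ by (b).
Lemma~\ref{rough} gives a Gaussian tail for $Z$, uniformly in the cell. Hence
\eqref{unif} and Lemma~\ref{short} show that for every large $\mu$, and then
for $w/\delta$ large,
\begin{equation}\label{cell}
\E\,e^{\mu Z}\le2+\sum_{x\ge1}e^{\mu x}\,q_{2x-1}\Bigl(\frac{1-2\eps}\ell\Bigr)
\le\exp\Bigl((1+C\eps)\frac{3\ell\mu^2}{8\pi}\Bigr).
\end{equation}
The last step uses
$\sup_x\bigl(\mu x-\frac{2\pi}3\rho x^2\bigr)=3\mu^2/(8\pi\rho)$.

We shall take $H$ large and fixed, so that $h\to0$ and $h/\delta\to\infty$.
Near a point $p$ of its middle level curve, a strip $S$ is asymptotically a
straight band of Euclidean width $w=h/|\nabla f(p)|$. This is uniform, because
$F$ is compact. Place cells along this curve, with their long sides parallel
to it, leaving gaps of length $w$ between them. The curve has a bounded number
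of components, and on each we are left with end pieces of length $O(\ell w)$.
The cells are disjoint and lie in $S$. By the coarea formula, the number $n$
of cells in all the strips satisfies
$$
n\le(1+o(1))\sum_S\frac1{\ell h}\int_{\text{middle curve}}|\nabla f|\,ds
\le(1+o(1))\,\frac D{\ell h^2}.
$$

Cover the part of $S$ within distance $w$ of the gaps and end pieces by disks
of radius $w/10$. For all the strips together, $Cn+O(\ell/h)$ disks suffice,
and their overlap is bounded independently of $\ell$. A path across $S$ either
crosses a cell, or meets one of these disks and leaves its double. Distinct
components of $S$ give distinct components of a cell. Consequently
$$
\sum_SX(S)\le\sum_{\rm cells}Z+\sum_{\rm disks}Y .
$$

The variables $Z$ are independent. The variables $Y$ fall into a bounded
number of independent families, and $\E\,e^{tY}\le e^{C(1+t^2)}$ by
Lemma~\ref{rough}. Apply H\"older's inequality with exponents $1+\eps$ and
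$1+1/\eps$. By~\eqref{cell}, for fixed large $\mu$ and small $h$ and
$\delta/h$,
$$
\log\E\exp\Bigl(\mu\sum_SX(S)\Bigr)
\le\Bigl((1+C\eps)\frac{3\ell}{8\pi}+\frac C\eps\Bigr)\frac{\mu^2D}{\ell h^2}
\le(1+C\eps)\,\frac3{8\pi}\,\frac{\mu^2D}{h^2}.
$$
Now take $\mu=4\pi H/(3D)$, with $H$ large, and use Markov's inequality.
\QED

\proofof{Theorem~\ref{ohm}}
By reflection, $(\p u)^2$ extends to a meromorphic quadratic differential on
the double of $\Sigma$. Its poles are at most simple, and lie at the endpoints
of $I$ and $J$. In particular, $u$ has finitely many critical points, and all
but finitely many values in $(0,1)$ are regular.

For the upper bound, take $f=u$, so that $D=1/R$. Choose a finite union
$F\subset(0,1)$ of closed intervals of regular values, of total length greater
than $1-\eps$. For small $h$, it accommodates disjoint strips of total width
at least $1-\eps$. Each spanning cluster crosses each strip, so
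$h\sum_SX(S)\ge(1-\eps)N$. Lemma~\ref{strips} with $W=(1-\eps)k$ gives the
upper bound.

For the lower bound, note that all but finitely many gradient lines of $u$
starting on $I$ reach $J$ without meeting a critical point or another part of
the boundary. Their total flux is $1/R$. Let $v$ be a local harmonic conjugate
of $u$. We can then find finitely many disjoint regions which the coordinate
$u+iv$ identifies with rectangles $[0,1]\times V$, where the closed intervals
$V$ have total length at least $(1-\eps)/R$. By reflection in $I$ and $J$,
these regions extend disjointly to $[-\eps',1+\eps']\times V$ for some
$\eps'\in(0,\eps)$, with the added parts lying outside $\Sigma$.

Fix an odd $j\ge3$. Put $n=\lceil2k/(j-1)\rceil$ and $b=(1-2\eps)/(Rn)$. For
large $k$, our regions contain $n$ {\bf tubes} of the form
$[-\eps',1+\eps']\times[v_0,v_0+b]$, separated by gaps of order $b$. Observe
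that $b\to0$ and $b/\delta\to\infty$. We claim that each tube $Q$ satisfies
\begin{equation}\label{tube}
\P[M(Q)\ge j]\ge\exp\Bigl(-(1+C\eps)\,\frac{\pi j(j+1)}{6b}\Bigr).
\end{equation}

Fix a large $\ell$, and cover $Q$ by pieces of coordinate length at most
$\ell b$, with consecutive pieces overlapping in length $b$. Each piece is
asymptotically a Euclidean rectangle. For each piece, require $j$ disjoint
black crossings of a slightly longer and narrower Euclidean rectangle.
By~\eqref{unif}, this has probability at least $q_j(\ell+1)/2$. Cover the
middle cross-section of each overlap by a bounded number of disks $B(x,r)$,
where $r$ is a tenth of the local width of the tube, and require the events
$\mathcal G(x,r,j)$.

A path from the bottom to the top of $Q$ either stays in one piece or
traverses an overlap. In both cases it has at least $j$ black sites, so
$M(Q)\ge j$ by (a). By Harris, Lemma~\ref{rough} and~\eqref{long}, each piece
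contributes a factor of at least
$\exp\bigl(-\frac\pi6j(j+1)\ell-O_j(1)\bigr)$ to the probability. There are at
most $(1+2\eps)/((\ell-1)b)+1$ pieces. Taking $\ell$ large in terms of $j$ and
$\eps$ proves~\eqref{tube}.

By (b), the bound~\eqref{tube} also holds for the event that $Q$ has $j$
crossings of alternating colors, the first and last being white. Each of the
$(j-1)/2$ black crossings then contains a path in $\Sigma$ from $I$ to $J$.
The cluster of this path is trapped between two white crossings, because the
ends of the tube lie outside $\Sigma$. So if the event occurs in all $n$
tubes, then $N\ge k$. By independence,
$$
\log\P[N\ge k]\ge-(1+C\eps)\frac{\pi j(j+1)\,n}{6b}
\ge-(1+C\eps+o(1))\,\frac{j(j+1)}{(j-1)^2}\cdot\frac{2\pi}3Rk^2 .
$$
Let $\eps\to0$ and $j\to\infty$.
\QED

\proofof{Theorem~\ref{left}}
We apply Lemma~\ref{strips} to a perturbation of $u$ with a vortex at $z$.
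Write $L=L(z)$ and $\theta=\theta(z)$, and fix $\xi>0$. Choose a smooth map
$\psi:\Sigma\setminus\{z\}\to\R/\Z$ as follows. It vanishes near $I\cup J$,
and equals $\pm\arg(\,\cdot-z)/2\pi$ near $z$. Its increment along a simple
path from $I$ to $J$ is $1$ if the path passes to the left of $z$, and $0$
otherwise.

For small $r$, put $\Sigma_0=\Sigma\setminus B(z,r)$ and $a=\pm\sqrt r$, and
let $f=u+a\psi$, with values in $\R/a\Z$. The current passing to the left of
$z$ is $\theta/R$, and Stokes' formula gives
$\int_{\Sigma_0}\nabla u\cdot\nabla\psi=\theta/R+O(r)$. Also
$\int_{\Sigma_0}|\nabla\psi|^2=O(\log(1/r))$. Hence, as $r\to0$,
\begin{equation}\label{energy}
D\le\bigl(1+2a\theta+o(|a|)\bigr)/R .
\end{equation}

Call a spanning cluster {\bf bad} if it has no path from $I$ to $J$ in
$\Sigma_0$, and let $N_{\rm bad}$ be the number of these. Given $\eps>0$,
\eqref{narrow} shows that $\P[N_{\rm bad}>\eps k]\le e^{-3Rk^2}$ when $r$ is
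small and $k$ is large. By Theorem~\ref{ohm}, this is negligible compared with
$\P[N\ge k]$.

By planarity, at most one spanning cluster has paths on both sides of $z$, and
at most one contains a circuit around $z$. Discard these. In every other
cluster which is not bad, choose a simple path from $I$ to $J$ in $\Sigma_0$.
The increment of $f$ along it is $1+a$ if the cluster is counted by $L$, and
$1$ otherwise, up to an error tending to $0$ with $\delta$.

In a bad cluster, take a simple path from $I$ to $J$, and keep its part before
the first visit to $B(z,r)$ and its part after the last visit. These two parts
are not joined by a black path in $\Sigma_0$. Together with an arc of
$\p B(z,r)$ they form a simple path from $I$ to $J$. So their increments add
up to at least $1-C|a|$.

By Sard's theorem, the values of $f$ that are not regular form a compact null
set. Thus for any $\eps'>0$ and small $h$, we can choose disjoint strips
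covering all but a fraction $\eps'$ of the circle. A path with increment
$\Delta$ then crosses strips of total width at least
$(1-\eps')|\Delta|-\eps'$, where a strip is counted once for each of its lifts
to $\R$ that is crossed. Crossings of different lifts of $S$ lie in different
components of the black sites of $S$, since otherwise the cluster would
contain a circuit around $z$. It follows that
$$
h\sum_SX(S)\ge(1-C\eps')N+aL-C|a|\,N_{\rm bad}-C .
$$

Choose $\eps$ small in terms of $\xi$, then $r$ small, and then $\eps'$ much
smaller than $|a|\xi$. Suppose that $N\ge k$, $N_{\rm bad}\le\eps k$ and
$a(L-\theta k)\ge|a|\xi k$. For large $k$, the right hand side above is then
at least
$$
W:=(1+a\theta+|a|\xi/2)\,k .
$$
By~\eqref{energy}, $W^2/D\ge(1+|a|\xi/2)Rk^2$ when $r$ is small. So
Lemma~\ref{strips} and Theorem~\ref{ohm} show that this event is also
negligible compared with $\P[N\ge k]$. The two signs of $a$ together give
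$\P\bigl[\,|L-\theta k|\ge\xi k\bigm|N\ge k\bigr]\to0$.
\QED

\proofof{Theorem~\ref{inverse}}
We first recover the resistances. Let $I,J$ be disjoint closed subarcs of
$\Gamma_1$, and divide each into finitely many short subarcs. Form a bipartite
graph by joining a subarc $I'$ of $I$ to a subarc $J'$ of $J$ when
$I'\leftrightarrow J'$. Form the corresponding graph in $\Sigma_2$, using
$\phi$. By the hypothesis and inclusion--exclusion, the laws of the two graphs
are asymptotically equal.

If no subarc carries sites of two different spanning clusters, then $N$ is the
number of components of the graph that contain an edge. Suppose instead that a
subarc of length $r$ carries two. In a conformal boundary coordinate, a
half-annulus around it with radii $Cr$ and $c$ then has three crossings,
colored black, white and black. By (b) and~\eqref{long}, the limiting
probability of this is $O(r^2)$. On either surface, the sum of these bounds
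tends to $0$ as the subdivision is refined. Hence, for every fixed $k$,
$$
\P[N(I,J)\ge k]-\P[N(\phi(I),\phi(J))\ge k]\to0\qquad\hbox{as }\delta\downarrow0 .
$$
Theorem~\ref{ohm} determines the exponential rate of both terms when
$\delta\downarrow0$ first and $k\to\infty$ afterwards. Therefore
\begin{equation}\label{sameR}
R(I,J)=R(\phi(I),\phi(J)).
\end{equation}

What remains is a Calder\'on problem. The Dirichlet-to-Neumann map is known to
determine a surface, by Lassas and Uhlmann~\cite{LU} and
Belishev~\cite{Belishev}. We give a direct argument from~\eqref{sameR}, which
like that of~\cite{LU} rests on analytic continuation.

On either surface, let $G$ be the symmetric Neumann function. On the boundary
arc, $G(x,y)+\pi^{-1}\log|x-y|$ is smooth near the diagonal. By Thomson's
principle, $R(I,J)$ is the minimum of $\iint G\,d(\mu-\nu)\,d(\mu-\nu)$ over
probability measures $\mu$ on $I$ and $\nu$ on $J$. So when $I$ and $J$ shrink
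to distinct points $x$ and $y$,
$$
R(I,J)=e(I)+e(J)-2G(x,y)+o(1),
$$
where $e(I)$ is the least energy of a probability measure on $I$. Put
$V_{y,y'}=G(\cdot,y)-G(\cdot,y')$. When $I,I',J,J'$ shrink to four distinct
points $x,x',y,y'$, we get
$$
R(I,J')+R(I',J)-R(I,J)-R(I',J')\to2\bigl(V_{y,y'}(x)-V_{y,y'}(x')\bigr).
$$
Thus~\eqref{sameR} implies that
\begin{equation}\label{sameV}
V_{y,y'}=V_{\phi(y),\phi(y')}\circ\phi+{\rm const}
\qquad\hbox{on }\Gamma_1\setminus\{y,y'\}.
\end{equation}
The functions $V$ are real analytic on the boundary, away from their poles.
Given $x\in\Gamma_1$, take $y$ close to $x$. The two functions $V$
in~\eqref{sameV} then have nonzero derivatives at $x$ and at $\phi(x)$,
respectively. Hence $\phi$ is an analytic diffeomorphism.

Let $\hat\Sigma_i$ be the double of $\Sigma_i$. By reflection,
$\omega_{y,y'}:=2\,\p V_{y,y'}$ extends to a meromorphic differential on the
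double, whose only poles are simple poles at $y$ and $y'$. Along the boundary
it equals $dV_{y,y'}$. Let $\mathcal K_i$ be the field generated over $\C$ by
the ratios $\omega_{y,y'}/\omega_{w,w'}$, with $y\ne y'$ and $w\ne w'$ in
$\Gamma_i$. A meromorphic function on $\hat\Sigma_i$ is determined by its
restriction to $\Gamma_i$. So, by~\eqref{sameV}, composition with $\phi$ is an
isomorphism $\mathcal K_2\to\mathcal K_1$.

We claim that $\mathcal K_i$ is the whole field of meromorphic functions on
$\hat\Sigma_i$. It contains nonconstant functions. If it were a proper
subfield, all its elements would therefore factor through a holomorphic map
$p$, of degree at least $2$, from $\hat\Sigma_i$ to a compact Riemann surface.
Fix $w,w'$. Choose $y\in\Gamma_i$ so that its fiber under $p$ is unramified
and contains no zero or pole of $\omega_{w,w'}$. Choose $y'\in\Gamma_i$
outside this fiber. Then $\omega_{y,y'}/\omega_{w,w'}$ has a pole at $y$ and
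is finite at the other points of the fiber, which is a contradiction.

An isomorphism of function fields over $\C$ comes from a biholomorphic map
$\Phi:\hat\Sigma_1\to\hat\Sigma_2$. Since meromorphic functions separate
points, $\Phi=\phi$ on $\Gamma_1$. Let $\sigma_i$ be the reflection of
$\hat\Sigma_i$ in $\p\Sigma_i$. The holomorphic maps $\Phi$ and
$\sigma_2\circ\Phi\circ\sigma_1$ agree on $\Gamma_1$, and hence everywhere.
So $\Phi(\p\Sigma_1)=\p\Sigma_2$, and $\Phi$ takes $\Sigma_1$ onto $\Sigma_2$
or onto its mirror image. Accordingly, $\Phi$ or $\sigma_2\circ\Phi$ is the
required extension.
\QED

\bigskip\noindent{\bf Discussion.}
Conformal invariance entered the proofs only through (c), for small simply
connected quads. No exploration process on the surface was needed, which is
why the topology causes no difficulty. The slicing into strips and tubes
refines Aizenman's argument~\cite{Aizenman}, and the gluing in~\eqref{tube} is
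as in~\cite{SW}. The idea behind Lemma~\ref{short}, of building a large
deviation event from smaller copies of itself, is familiar in first passage
percolation~\cite{BGS,DT}. The point here is that the seams cost only
$o(j^2)$, so that the known half-plane exponents fix the constant.

The results concern only the triangular grid, and Theorem~\ref{ohm} gives only
the leading order; it is not a closed formula for fixed $k$. The proof of
Theorem~\ref{inverse} uses events with arbitrarily many arcs. We do not know
whether the probabilities $\P[I\leftrightarrow J]$ for a single pair of arcs,
which in the disk are given by Cardy's formula, already determine the surface.

\end{document}
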